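\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\mathop{\mathrm{sup}^{+}}}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
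\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title[The Calabi functional of a degeneration]
{The Calabi functional and finite energy metrics on a degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Frey's conjecture on the Calabi functional for a polarized family over
a formal disc with smooth special fiber. The infimum of the Calabi functional on
the special fiber equals the largest rate at which the non-Archimedean Mabuchi
functional decreases among finite energy metrics on the generic fiber. Models
over finite base changes already give this value. The main step is to
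approximate finite energy metrics over $\C(\!(t)\!)$ by model metrics with
converging entropy, which we do by repeatedly differentiating a linear system.
As a consequence, the special fiber is K-semistable if and only if the family
minimizes the Mabuchi functional among all metrics of finite energy.
\end{abstract}

\maketitle

\section{Introduction}
Let $(\cX,\cL)$ be a smooth polarized family over $R:=\C[\![t]\!]$ with
connected fibers of dimension $n \geq 1$. We write $(X_0,L_0)$ for the special
fiber, $(X,L)$ for the generic fiber over $\bK:=\C(\!(t)\!)$, and $V:=(L^n)$. For
a K\"ahler metric $\omega \in c_1(L_0)$, let $S(\omega)$ be the trace of the Ricci
form $\Ric(\omega) \in c_1(X_0)$. Its average is
$\bar S=-n(K_X \cdot L^{n-1})/V$. The {\it Calabi functional} is
$\|S(\omega)-\bar S\|_{L^2}$, where all $L^q$-norms refer to the probability
measure $\omega^n/V$.

Donaldson \cite{Don05} bounded this functional from below by the normalized
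Donaldson-Futaki invariants of test configurations, and conjectured that the
bound is sharp. Xia \cite{Xia21} obtained equality with finite energy geodesic
rays in place of test configurations, and Hisamoto \cite{His26} has recently
proved the conjecture itself.

A test configuration modifies the trivial family with fiber $X_0$. In moduli
theory one has to modify the given family instead, that is, to compare
$(\cX,\cL)$ with the other normal polarized models $(\cX',\cL')$ of $(X,L)$. Let
$\CM(\cX',\cL')$ be the CM degree of such a model minus that of $(\cX,\cL)$, and
$d_2(\cX',\cL')$ its normalized $L^2$-distance from $(\cX,\cL)$. Frey
\cite[Theorem 1.2]{Fre26} proved that
\begin{equation} \label{Frey}
\inf_\omega \|S(\omega)-\bar S\|_{L^2} \geq
\frac{-\CM(\cX',\cL')}{d_2(\cX',\cL')}.
\end{equation}
He conjectured that the supremum of the right hand side gives equality once
non-Archimedean metrics of finite energy are included
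\cite[Section 1.1]{Fre26}.

To state this precisely, let $\cH \subset \cE^2 \subset \cE^1$ be the spaces of
Fubini-Study metrics, of metrics at finite $L^2$-distance, and of finite energy
metrics on $L$ over the Berkovich space $X^\an$. The CM degree and the distance
are replaced by the Mabuchi functional $M$ and the norm $\|\cdot\|_2$; all
definitions and normalizations are in Section \ref{PRE}. The conjecture contains
two assertions: the inequality \eqref{Frey} survives on the much larger space
$\cE^2$, and it is sharp there. We prove both. Below, $\supp$ denotes the maximum
of $0$ and the supremum over objects with nonzero denominator. This convention is
needed in the K-semistable case, as it is for Donaldson's conjecture.

\begin{thm} \label{MAIN}
Let $(\cX,\cL)$ be a smooth polarized family over $R$. Then
\[
\inf_{\omega \in c_1(L_0)} \|S(\omega)-\bar S\|_{L^2}
=\supp_{\phi \in \cE^2} \frac{-M(\phi)}{\|\phi\|_2}
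=\supp_{\phi \in \cH} \frac{-M(\phi)}{\|\phi\|_2}
=\supp_{(\cX',\cL')} \frac{-\CM(\cX',\cL')}{d_2(\cX',\cL')},
\]
where $(\cX',\cL')$ runs through the models of $(X,L)$ over the rings
$\C[\![t^{1/d}]\!]$, $d \geq 1$.
\end{thm}

In particular, equality holds for every class of metrics between $\cH$ and
$\cE^2$. For sharpness we lift test configurations of $X_0$ to models of $X$ and
use Hisamoto's theorem. The extension of \eqref{Frey} to $\cE^2$ does not depend
on that theorem, and holds for every pair of conjugate exponents in $(1,\infty)$
(Proposition \ref{LOW}). The difficulty is that the entropy part $\Ent$ of $M$ is
only lower semi-continuous, so a lower bound for $M$ on $\cH$ does not pass to
limits. We overcome it by the next theorem, which needs no assumption on the
reduction of $X$. Here $I$ is the usual quasi-metric on $\cE^1/\R$.

\begin{thm} \label{ENT}
Let $(X,L)$ be a smooth polarized variety over $\bK$. For every $\phi \in \cE^1$
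there is a sequence $\phi_j \in \cH$ such that
\[
I(\phi_j,\phi) \to 0, \qquad \Ent(\phi_j) \to \Ent(\phi).
\]
\end{thm}

Over a trivially valued field, the corresponding statement is the regularization
conjecture of Boucksom-Jonsson \cite{BJ18}. Li \cite{Li22,Li21} reduced it to a
problem on Fujita approximations, which was solved by Trusiani \cite{Tru26}. Our
reduction to finitely supported Monge-Amp\`ere measures follows Boucksom-Jonsson
and Li. For the remaining step we give a direct argument, which does not use
\cite{Tru26}. We enlarge a linear system again and again by its logarithmic
derivatives. Each step raises the Monge-Amp\`ere energy by at least a fixed
multiple of the excess entropy, while the total rise is small. Hence one of the
iterates has small excess entropy. Differentiation of linear systems is a
classical tool, used for instance by Ein-K\"uchle-Lazarsfeld \cite{EKL95}.

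The two theorems give a variational description of K-semistable reduction.

\begin{thm} \label{MIN}
For a smooth polarized family $(\cX,\cL)$ over $R$, the following are equivalent:
\begin{enumerate}
\item $(X_0,L_0)$ is K-semistable.
\item $(\cX,\cL)$ minimizes the CM degree after every finite base change.
\item The metric defined by $(\cX,\cL)$ minimizes $M$ on $\cE^1$.
\end{enumerate}
\end{thm}

The implication from (1) to (2) is the case of a smooth special fiber in the
semistable part of Odaka's CM minimization conjecture; see \cite{Hat24} for the
conjecture and earlier results. That implication already follows by combining
\cite{Fre26} and \cite{His26}. Our contribution is the equivalence with (3).

Section \ref{PRE} collects what we need from non-Archimedean pluripotential
theory. Section \ref{APP} introduces the iteration on linear systems and contains
the proof of Theorem \ref{ENT}. In Section \ref{CAL} we treat the two
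inequalities of Theorem \ref{MAIN} in turn, and deduce Theorem \ref{MIN}.

\section{Preliminaries} \label{PRE}
\subsection{Finite energy metrics and the Mabuchi functional} \label{FEM}
In this subsection and in Section \ref{APP}, $(X,L)$ is any smooth, geometrically
connected polarized variety over $\bK$. An {\it snc model} is a regular
projective model over $R$ whose special fiber has simple normal crossing support.
After replacing $L$ by a multiple, we may fix an snc model $\cX$ and an ample line
bundle $\cL$ on it extending $L$. All other snc models will be blow-ups of $\cX$
along ideals supported in the special fiber. These are cofinal among all models.

We normalize points $v \in X^\an$ by $v(t)=1$ and write $|\cdot|=e^{-v}$. A
component $F$ of multiplicity $b_F$ in the special fiber of an snc model $\cY$
defines a {\it divisorial point} $v_F:=b_F^{-1}\ord_F$, called a {\it vertex} of
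$\cY$. The norm $|s|$ of a section $s \in H^0(X,kL)$ is taken in the model metric
of $\cL$. Using this metric, we identify metrics on $L$ with functions on $X^\an$.

For a finite set $\cS \subset H^0(X,kL)$ without common zeros, put
\[
\Phi_\cS:=\max_{s \in \cS} \log|s|, \qquad \phi_\cS:=\frac{1}{k}\Phi_\cS.
\]
The functions $\phi_\cS$ form the space $\cH$. It is stable under maxima, rational
convex combinations and addition of rational constants. Decreasing limits of nets
in $\cH$, other than $-\infty$, are called {\it psh}. If $\cS$ generates a line
bundle $\cM$ on an snc model $\cZ$, then
\begin{equation} \label{MAF}
\MA(\phi_\cS)=\frac{1}{Vk^n} \sum_{F} b_F\,(\cM|_F)^n\, \delta_{v_F},
\end{equation}
where $F$ runs through the components of $\cZ_0$. Mixed Monge-Amp\`ere measures
are also normalized to have mass one. The energy $E$ is determined by $E(0)=0$ and
\begin{equation} \label{EDF}
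E(\psi)-E(\phi)=\frac{1}{n+1} \sum_{i=0}^n \int (\psi-\phi)
\MA(\phi^{[i]},\psi^{[n-i]}),
\end{equation}
where $[i]$ indicates $i$ repetitions. It extends to psh functions by
monotonicity, and $\cE^1:=\{E>-\infty\}$. The mixed measures and \eqref{EDF}
extend to $\cE^1$. There $E$ is concave, and
\begin{equation} \label{CON}
E(\psi)-E(\phi) \leq \int (\psi-\phi)\MA(\phi).
\end{equation}
We also set
\[
I(\phi,\psi):=\int (\phi-\psi)(\MA(\psi)-\MA(\phi)) \geq 0.
\]
For this material see \cite{BFJ15,BFJ16,BE21}. We will use the following known
facts.

\vspace{2mm}

(F1) \emph{Every continuous psh function is a uniform limit of elements of $\cH$,
and $\MA$ is weakly continuous under uniform convergence} \cite{BFJ15,BE21}.

\vspace{2mm}

(F2) \emph{Let $p_\cY \colon X^\an \to \Sk(\cY)$ be the retraction onto the dual
complex of an snc model $\cY$. The restrictions of all psh functions to
$\Sk(\cY)$ form an equicontinuous family. For each psh function $\phi$, the net
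$\phi \circ p_\cY$ decreases to $\phi$} \cite{BFJ16}. Recall that the rational
points of $\Sk(\cY)$ are divisorial.

\vspace{2mm}

(F3) \emph{A probability measure $\mu$ supported on finitely many divisorial
points equals $\MA(\phi)$ for a continuous psh function $\phi$. If $\psi$ is psh
and $\psi \leq \phi$ on the support of $\mu$, then $\psi \leq \phi$ everywhere.}
This is proved in \cite{BFJ15} under an algebraicity assumption, which is removed
in \cite{BGJKM20}.

\vspace{2mm}

(F4) \emph{We have $I(\phi,\psi) \leq C_n(I(\phi,\chi)+I(\chi,\psi))$ on $\cE^1$.
If $I(\phi_j,\phi) \to 0$, then $\MA(\phi_j) \to \MA(\phi)$ weakly. Moreover,
there is $\alpha=\alpha(n)>0$ such that
\begin{equation} \label{HOL}
\bigg| \int (\phi-\psi)(\MA(\chi)-\MA(0)) \bigg| \leq C\, I(\phi,\psi)^\alpha,
\end{equation}
where $C$ depends only on $n$ and on an upper bound for $I(\phi,0)$, $I(\psi,0)$
and $I(\chi,0)$.} Estimates of this kind go back to \cite{BBGZ13}. The treatment
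in \cite{BJ23} covers the present setting for functions in $\cH$, and the
estimates pass to $\cE^1$ by decreasing approximation.

\vspace{2mm}

For an snc model $\cY$, the sheaf $\Omega^{\log}_{\cY/R}$ of relative logarithmic
differentials is locally free of rank $n$, since the residue characteristic is
zero. Let $K^{\log}_\cY$ be its determinant. If $\pi \colon \cZ \to \cY$ is a
morphism of snc models, then $K^{\log}_{\cZ/\cY}:=K^{\log}_\cZ-\pi^*K^{\log}_\cY$
is an effective vertical divisor. Let $A_\cY$ be the continuous function on
$X^\an$ whose value at $v$ is $v$ of a local equation of $K^{\log}_{\cY/\cX}$. The
{\it log discrepancy} is the lower semi-continuous function
\[
A:=\sup_\cY A_\cY \geq 0.
\]
It satisfies $A \circ p_\cY=A_\cY$ (see \cite{MN15}). The {\it entropy} of
$\phi \in \cE^1$ is
\[
\Ent(\phi):=\int A\, \MA(\phi) \in [0,\infty].
\]
Writing $c_1(L,\phi)$ for the curvature of the metric $\phi$, we define the Ricci
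energy and the {\it Mabuchi functional} by
\begin{gather*}
E_{\Ric}(\phi):=\frac{1}{V} \sum_{i=0}^{n-1} \int \phi\; c_1(K^{\log}_\cX) \wedge
c_1(L,\phi)^i \wedge c_1(L,0)^{n-1-i}, \\
M(\phi):=\Ent(\phi)+E_{\Ric}(\phi)+\bar S E(\phi),
\end{gather*}
as in \cite{BHJ17,BJ23}. The functional $E_{\Ric}$ is finite on $\cE^1$. We have
$M(0)=0$, and $M$ is invariant under adding constants.

\subsection{Spectral measures and CM degrees}
For the rest of Section \ref{PRE}, assume that $\cX$ is smooth over $R$. Put
$N_k:=\dim H^0(X,kL)$. A function $\phi \in \cH$ defines the norm
$\|s\|_{k\phi}:=\sup |s|e^{-k\phi}$ on $H^0(X,kL)$. There is an $R$-basis $(e_i)$
of $H^0(\cX,k\cL)$ which is orthogonal for this norm. The numbers
\[
\lambda_i:=-\log \|e_i\|_{k\phi}, \qquad \lambda_1 \geq \cdots \geq \lambda_{N_k},
\]
do not depend on the basis, and $|\lambda_i| \leq k \sup|\phi|$. Set
$w_k(\phi):=\sum_i \lambda_i$. By \cite{CM15,BE21}, the measures
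$N_k^{-1}\sum_i \delta_{\lambda_i/k}$ converge weakly to a probability measure
$\sigma_\phi$ on $\R$ with barycenter $E(\phi)$.

Each $\lambda_i$ is monotone in $\phi$. Therefore, if $\phi \leq \psi$, the
$L^1$-Wasserstein distance $W_1(\sigma_\phi,\sigma_\psi)$ equals $E(\psi)-E(\phi)$.
For arbitrary $\phi,\psi \in \cH$ this gives
\begin{equation} \label{WAS}
W_1(\sigma_\phi,\sigma_\psi) \leq 2E(\max\{\phi,\psi\})-E(\phi)-E(\psi).
\end{equation}
Since $E$ is continuous along decreasing nets, we can define $\sigma_\phi$ for
$\phi \in \cE^1$ as the $W_1$-limit along any net in $\cH$ decreasing to $\phi$.
The inequality \eqref{WAS} then holds on $\cE^1$.

\begin{dfn}
For $\phi \in \cE^1$ and $1<p<\infty$ we set
\[
\|\phi\|_p:=\bigg( \int_\R |\lambda-E(\phi)|^p\, d\sigma_\phi(\lambda) \bigg)^{1/p},
\qquad \cE^p:=\{\phi \in \cE^1 \mid \|\phi\|_p<\infty\}.
\]
\end{dfn}

Let $R_d:=\C[\![t^{1/d}]\!]$. A {\it model} of $(X,L)$ over $R_d$ is a normal
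flat projective $R_d$-scheme $\cX'$ with an ample $\Q$-line bundle $\cL'$, whose
generic fiber is identified with the base change of $(X,L)$. For divisible $k$,
choose a basis $(e_i)$ of $H^0(\cX,k\cL) \otimes R_d$ and numbers
$\lambda_i' \in \frac1d \Z$ such that $(t^{-\lambda_i'}e_i)$ is a basis of
$H^0(\cX',k\cL')$. We normalize the relative CM degree by the expansion
\begin{equation} \label{CMD}
\frac{1}{kN_k} \sum_i \lambda_i'=\text{const}-\frac{\CM(\cX',\cL')}{2k}+O(k^{-2}),
\end{equation}
and let $d_2(\cX',\cL')$ be the limit of the standard deviation of the numbers
$\lambda_i'/k$. Up to normalization these are the quantities of \cite{Fre26}.

We recall the standard comparison with metrics (see \cite{BE21} and
\cite[Section 4]{Fre26}; the intersection computation is that of
\cite[Section 7]{BHJ17}). A model defines a Fubini-Study metric $\phi$ on the base
change of $X$, and
\begin{equation} \label{CMM}
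d_2(\cX',\cL')=\|\phi\|_2, \qquad \CM(\cX',\cL') \geq M(\phi),
\end{equation}
with equality if $\cX_0'$ is reduced. With the normalization $v(t)=1$, the numbers
$\lambda_i$, $E(\phi)$ and $M(\phi)$ are unchanged by base change. Every
$\phi \in \cH$ is defined over some $R_d$ by a model with reduced special fiber,
and for such a model $\lambda_i'=\lambda_i$. Hence, for $\phi \in \cH$ and
divisible $k$,
\begin{equation} \label{EXP}
\frac{w_k(\phi)}{kN_k}=E(\phi)-\frac{M(\phi)}{2k}+O(k^{-2}).
\end{equation}

\subsection{Continuity of the energy terms}
Let $v_0$ be the unique vertex of $\cX$. Then $\MA(0)=\delta_{v_0}$, and every psh
function attains its maximum at $v_0$.

\begin{lem} \label{CTY}
Let $\phi_j,\phi \in \cE^1$ vanish at $v_0$, and assume $I(\phi_j,\phi) \to 0$.
Then $E(\phi_j) \to E(\phi)$, $E_{\Ric}(\phi_j) \to E_{\Ric}(\phi)$ and
$W_1(\sigma_{\phi_j},\sigma_\phi) \to 0$.
\end{lem}
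\begin{proof}
If $\psi \in \cE^1$ vanishes at $v_0$, then
$-E(\psi) \leq I(\psi,0) \leq -(n+1)E(\psi)$. So $E(\phi_j)$ is bounded by (F4).
Put
\[
m_j:=\max\{\phi_j,\phi\}, \qquad \chi_j:=\tfrac14(0+\phi+\phi_j+m_j).
\]
These functions vanish at $v_0$, and their energies are bounded because $E$ is
monotone and concave. The locality of $\MA$ \cite{BFJ15} gives
$I(\phi_j,m_j)+I(m_j,\phi)=I(\phi_j,\phi)$. Since
$|\phi_j-\phi|=(m_j-\phi_j)+(m_j-\phi)$, two applications of \eqref{HOL} yield
\begin{equation} \label{LON}
\int |\phi_j-\phi| \MA(\chi_j) \to 0.
\end{equation}
Any mixed Monge-Amp\`ere measure formed from $0,\phi,\phi_j,m_j$ is at most
$4^n\MA(\chi_j)$. By \eqref{EDF} and \eqref{LON}, both $E(\phi_j)$ and $E(m_j)$
tend to $E(\phi)$. The convergence of $\sigma_{\phi_j}$ follows from \eqref{WAS}.

Finally, $E_{\Ric}(\phi_j)-E_{\Ric}(\phi)$ is the sum over $0 \leq i \leq n-1$ of
the integrals of $\phi_j-\phi$ against the signed measures
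\[
V^{-1}c_1(K^{\log}_\cX) \wedge c_1(L,\phi_j)^i \wedge c_1(L,\phi)^{n-1-i}.
\]
Choose $a$ so that $a\cL \pm K^{\log}_\cX$ are both ample. The total variation of
the measure above is at most $a\MA(0,\phi_j^{[i]},\phi^{[n-1-i]})$, so \eqref{LON}
applies again.
\end{proof}

\section{Approximation of the entropy} \label{APP}
\subsection{Differentiating a linear system} \label{DIF}
Fix an snc model $\pi \colon \cY \to \cX$, and put
\[
B:=A-A_\cY \geq 0.
\]
As $A_\cY$ is continuous, $B$ is the part of $A$ that we have to control. Let $\cT$
be the dual of $\Omega^{\log}_{\cY/R}$. Its local sections are $R$-linear
derivations preserving the ideal of each component of $\cY_0$.

Since $\pi$ is the blow-up of a vertical ideal, some multiple $bL$ extends to an
ample line bundle $\cA$ on $\cY$. Enlarging $b$, we may assume that $\cA$ and
$\cT \otimes \cA$ are globally generated. Take also $a \geq 1$ such that $a\cL$ is
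globally generated. We fix finite generating sets
\[
\{u\} \subset H^0(\cX,a\cL), \qquad \{\tau\} \subset H^0(\cY,\cA), \qquad
\{\xi\} \subset H^0(\cY,\cT \otimes \cA),
\]
and define
\[
r:=a+b, \qquad h:=\frac1r \max_{u,\tau} \log|u\tau| \in \cH.
\]
Let $s \in H^0(X,kL)$. If $e$ is a local generator of $\cL$, write $s=fe^k$ and
$u=ge^a$, and set
\begin{equation} \label{DOP}
D_{u,\xi}s:=\Big( g\,\xi(f)-\frac{k}{a} f\,\xi(g) \Big) e^{k+a}.
\end{equation}
Here $\xi(f)$ and $\xi(g)$ take values in $\cA$. The expression does not depend on
$e$, so it defines an element of $H^0(X,(k+r)L)$. For a finite set
$\cS \subset H^0(X,kL)$ without common zeros, we define
\[
\cD\cS:=\{u\tau s\} \cup \{D_{u,\xi}s\} \subset H^0(X,(k+r)L),
\]
where $s$ ranges over $\cS$ and $u,\tau,\xi$ over the fixed generators. This set
again has no common zeros.

\begin{lem} \label{KEY}
The map $\cD$ has the following properties:
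\begin{enumerate}
\item $\Phi_{\cD\cS} \geq \Phi_\cS+rh$ on $X^\an$.
\item $\Phi_{\cD\cS}=\Phi_\cS+rh$ at every vertex of $\cY$.
\item $\Phi_{\cD\cS} \geq \Phi_\cS+rh+\frac1n B$ on the support of $\MA(\phi_\cS)$.
\end{enumerate}
\end{lem}
\begin{proof}
The products $u\tau s$ give (1).

Let $v$ be a divisorial point with center $y \in \cY$. Near $y$, choose a generator
$e$ of $\pi^*\cL$ and a frame $\xi_1,\ldots,\xi_n$ of $\cT$, and write $s=f_se^k$
for $s \in \cS$. We claim that, at $v$,
\begin{equation} \label{LOC}
\Phi_{\cD\cS}=rh+\log \max_{s \in \cS}
\max\{|f_s|,|\xi_1f_s|,\ldots,|\xi_nf_s|\}.
\end{equation}
Indeed, a generator of $\pi^*(a\cL) \otimes \cA$ at $y$ has norm $e^{rh(v)}$. The
function $g$ in \eqref{DOP} and its derivatives $\xi_ig$ are regular at $y$, so
they have absolute value at most one. This proves ``$\leq$''. For the converse,
take $u$ such that $g$ is a unit at $y$. Then \eqref{DOP} expresses $\xi(f_s)$ as
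a combination of $D_{u,\xi}s$ and $f_s$ with coefficients regular at $y$. Since the
sections $\xi$ generate $\cT \otimes \cA$, we obtain ``$\geq$''.

(2) Let $v=v_F$ be a vertex of $\cY$. Each $\xi_i$ preserves the ideal of $F$, so
$|\xi_if| \leq |f|$ at $v$ for every rational function $f$. Now apply \eqref{LOC}.

(3) Take an snc model $\cZ$ dominating $\cY$ on which $\cS$ generates a line bundle
$\cM$. By \eqref{MAF}, a point in the support of $\MA(\phi_\cS)$ has the form
$v=v_F$, where $F \subset \cZ_0$ and $(\cM|_F)^n>0$. The map from $F$ to projective
space defined by $\cS$ is then generically finite onto its image. So we can choose
$s_0,\ldots,s_n \in \cS$ such that $s_0$ generates $\cM$ at the generic point of
$F$, and the functions
\[
z_j:=s_j/s_0, \qquad j=1,\ldots,n,
\]
restrict to a transcendence basis of $\C(F)$ over $\C$. In particular
$|z_j|=1$ and $\log|f_{s_0}|=\Phi_\cS$ at $v$.

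The multiplicity $b_F$ is invertible in $\C$, so the natural map
$\Omega_F \to \Omega^{\log}_{\cZ/R}|_F$ is an isomorphism at the generic point of
$F$. Hence $dz_1 \wedge \cdots \wedge dz_n$ generates $K^{\log}_\cZ$ there. Let
$\Theta$ be the generator of $K^{\log}_\cY$ dual to
$\xi_1 \wedge \cdots \wedge \xi_n$. Then
\[
dz_1 \wedge \cdots \wedge dz_n=\det(\xi_iz_j)\,\Theta.
\]
Thus $\det(\xi_iz_j)^{-1}$ is a local equation of $K^{\log}_{\cZ/\cY}$ at the
generic point of $F$, and
\[
\log|\det(\xi_iz_j)|(v)=A_\cZ(v)-A_\cY(v)=B(v).
\]
By the ultrametric inequality, $|\xi_iz_j| \geq e^{B/n}$ at $v$ for some $i,j$.
Since
\[
f_{s_0}\,\xi_iz_j=\xi_if_{s_j}-z_j\,\xi_if_{s_0},
\]
one of $|\xi_if_{s_j}|$ and $|\xi_if_{s_0}|$ is at least $e^{B/n}|f_{s_0}|$.
Together with \eqref{LOC}, this proves (3).
\end{proof}

\subsection{For finitely supported Monge-Amp\`ere measures}
We now iterate $\cD$ and follow the energy along the iteration.

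\begin{prop} \label{FIN}
Let $\phi$ be a continuous psh function such that $\MA(\phi)$ is supported on
finitely many divisorial points. Then there are $\phi_j \in \cH$ converging
uniformly to $\phi$ with $\Ent(\phi_j) \to \Ent(\phi)$.
\end{prop}
\begin{proof}
Choose $\cY$ so that every point in the support of $\MA(\phi)$ is a vertex of
$\cY$. Let $B,r,h,\cD$ be as in Section \ref{DIF}, and put $C:=\sup|h-\phi|$.

Fix a rational number $\e \in (0,1/2)$. By (F1), there is a finite set
$\cS_0 \subset H^0(X,k_0L)$ without common zeros such that
\[
\phi-\e^2 \leq \phi_{\cS_0} \leq \phi.
\]
Raising all sections in $\cS_0$ to the same power does not change $\phi_{\cS_0}$.
So we may assume that $J:=\e k_0/((1-\e)r)$ is an integer. Put $k:=k_0+Jr$, so that
$Jr=\e k$. For $0 \leq \ell \leq J$, define
\[
\cS_\ell:=\cD^\ell\cS_0, \qquad \theta_\ell:=\frac{(J-\ell)r}{k} \in [0,\e],
\]
\[
\psi_\ell:=\frac1k\big(\Phi_{\cS_\ell}+(J-\ell)rh\big)
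=(1-\theta_\ell)\phi_{\cS_\ell}+\theta_\ell h \in \cH.
\]

\vspace{2mm}

\textbf{(Lower bound for each step)}
By Lemma \ref{KEY}, we have $\psi_{\ell+1} \geq \psi_\ell$ everywhere, and
$\psi_{\ell+1}-\psi_\ell \geq B/(nk)$ on the support of $\MA(\phi_{\cS_\ell})$.
Multilinearity gives $\MA(\psi_\ell) \geq 2^{-n}\MA(\phi_{\cS_\ell})$. All terms in
\eqref{EDF} for the pair $\psi_\ell,\psi_{\ell+1}$ are nonnegative. Keeping only
the term with $\MA(\psi_\ell)$, we get
\begin{equation} \label{STP}
E(\psi_{\ell+1})-E(\psi_\ell) \geq \frac{1}{2^nn(n+1)k}
\int B\,\MA(\phi_{\cS_\ell}).
\end{equation}

\vspace{2mm}

\textbf{(Upper bound for the sum)}
Put $\phi^\e:=(1-\e)\phi+\e h$. Then $|\phi^\e-\phi| \leq C\e$ and
$\phi^\e-\e^2 \leq \psi_0 \leq \phi^\e$. By Lemma \ref{KEY} (2), on the support of
$\MA(\phi)$ we have
\begin{equation} \label{VER}
\psi_J=\psi_0 \leq \phi^\e \leq \phi+C\e.
\end{equation}
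It follows from (F3) that $\psi_J \leq \phi+C\e$ everywhere. Hence
\begin{equation} \label{UNI}
\phi-C\e-\e^2 \leq \psi_\ell \leq \phi+C\e, \qquad 0 \leq \ell \leq J.
\end{equation}
The measure $\MA(\phi^\e)$ is the sum of $(1-\e)^n\MA(\phi)$ and a positive measure
of mass at most $n\e$. The function $\psi_J-\phi^\e$ is nonpositive on the support
of $\MA(\phi)$ by \eqref{VER}, and is at most $2C\e$ everywhere. So \eqref{CON}
gives $E(\psi_J)-E(\phi^\e) \leq 2nC\e^2$, and therefore
\begin{equation} \label{SUM}
E(\psi_J)-E(\psi_0) \leq (2nC+1)\e^2.
\end{equation}

\vspace{2mm}

\textbf{(Choice of the iterate)}
Sum \eqref{STP} over $0 \leq \ell<J$ and compare with \eqref{SUM}. Since
$k/J=r/\e$, there is an index $\ell$ with
\[
\int B\,\MA(\phi_{\cS_\ell}) \leq 2^nn(n+1)(2nC+1)\,r\e.
\]
Call this function $\phi_\e:=\phi_{\cS_\ell}$. From \eqref{UNI} and
$(1-\theta_\ell)(\phi_\e-\phi)=(\psi_\ell-\phi)-\theta_\ell(h-\phi)$ we obtain
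$|\phi_\e-\phi| \leq 4C\e+2\e^2$.

The constants $C$ and $r$ do not depend on $\e$. As $\e \to 0$, the functions
$\phi_\e$ thus converge uniformly to $\phi$, and (F1) gives
\[
\Ent(\phi_\e)=\int A_\cY \MA(\phi_\e)+\int B\,\MA(\phi_\e)
\longrightarrow \int A_\cY \MA(\phi).
\]
The limit is $\Ent(\phi)$, because $A=A_\cY$ at the vertices of $\cY$.
\end{proof}

\subsection{General case}
\begin{proof}[Proof of Theorem \ref{ENT}]
Let $\mu:=\MA(\phi)$ and $\eta>0$. The function $\phi$ is integrable for the Radon
measure $\mu$. By (F2) and monotone convergence for decreasing nets of continuous
functions, there is an snc model $\cY$ such that
\[
\int (\phi \circ p_\cY-\phi)\,d\mu \leq \eta.
\]
By equicontinuity, there is a Borel map $q$ from $\Sk(\cY)$ to a finite set of
rational points of $\Sk(\cY)$ such that, on $\Sk(\cY)$,
\[
|A \circ q-A| \leq \eta, \qquad |\psi \circ q-\psi| \leq \eta
\quad \text{for all psh } \psi.
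\]
Put $P:=q \circ p_\cY$. By (F3), $P_*\mu=\MA(\phi')$ for a continuous psh function
$\phi'$. Since $\phi' \leq \phi' \circ p_\cY$, we have
\[
I(\phi,\phi')=\int (\phi'-\phi' \circ P)\,d\mu+\int (\phi \circ P-\phi)\,d\mu
\leq \eta+2\eta.
\]
Since $A \circ p_\cY \leq A$, we also have $\Ent(\phi') \leq \Ent(\phi)+\eta$.

Proposition \ref{FIN} provides $\phi'' \in \cH$ with $|\phi''-\phi'| \leq \eta$ and
$\Ent(\phi'') \leq \Ent(\phi')+\eta$. Then $I(\phi',\phi'') \leq 2\eta$, and so by
(F4)
\[
I(\phi,\phi'') \leq 5C_n\eta, \qquad \Ent(\phi'') \leq \Ent(\phi)+2\eta.
\]
Taking $\eta=1/j$, we obtain $\phi_j \in \cH$ with $I(\phi_j,\phi) \to 0$ and
$\limsup \Ent(\phi_j) \leq \Ent(\phi)$. On the other hand $\MA(\phi_j) \to \mu$
weakly by (F4), and $A$ is nonnegative and lower semi-continuous. Hence
$\liminf \Ent(\phi_j) \geq \Ent(\phi)$.
\end{proof}

\section{The Calabi functional} \label{CAL}
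From now on $\cX$ is smooth over $R$. The values of elements of $\cH$ at $v_0$ are
rational. So for $\phi \in \cE^1$ with $\phi(v_0)=0$, we may normalize the sequence
in Theorem \ref{ENT} by $\phi_j(v_0)=0$. Lemma \ref{CTY} then gives
\begin{equation} \label{REG}
M(\phi_j) \to M(\phi), \qquad W_1(\sigma_{\phi_j},\sigma_\phi) \to 0.
\end{equation}

\subsection{The lower bound for finite energy metrics}
The convergence \eqref{REG} does not control $\|\phi_j\|_2$, so we cannot pass to
the limit in \eqref{Frey} directly. We first prove a truncated form of
\eqref{Frey} that is continuous for $W_1$. The method is the quantization argument
of Donaldson \cite{Don05} and Frey \cite{Fre26}.

Fix a K\"ahler metric $\omega \in c_1(L_0)$ and conjugate exponents
$p,q \in (1,\infty)$, and put $G:=S(\omega)-\bar S$.

\begin{lem} \label{TRU}
For $\phi \in \cH$, $c \in \R$ and $\rho>0$, we have
\begin{equation} \label{TRI}
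-M(\phi) \leq \|G\|_{L^q}
\bigg( \int \min\{|\lambda-c|,\rho\}^p\,d\sigma_\phi \bigg)^{1/p}
+\|G\|_{L^\infty} \int (|\lambda-c|-\rho)_+\,d\sigma_\phi.
\end{equation}
\end{lem}
\begin{proof}
Equip $L_0$ with a Hermitian metric of curvature $\omega$, and $H^0(X_0,kL_0)$ with
the $L^2$-product for $\omega^n/V$. Let $k$ be large and divisible. Take an
$R$-basis $(e_i)$ of $H^0(\cX,k\cL)$ which is orthogonal for $\|\cdot\|_{k\phi}$,
with rational exponents $\lambda_1 \geq \cdots \geq \lambda_{N_k}$. We apply the
Gram-Schmidt process to the restrictions $\bar e_i \in H^0(X_0,kL_0)$, and make
the same change of the $e_i$. This replaces $e_i$ by a $\C$-linear combination of
$e_1,\ldots,e_i$. So we may assume that $(\bar e_i)$ is orthonormal and that
\begin{equation} \label{NRM}
\|e_i\|_{k\phi} \leq e^{-\lambda_i}.
\end{equation}

Give the monomial $\bar e^\beta$ the weight
$\lambda(\beta):=\sum_i \beta_i\lambda_i$. For each $m$, choose monomials of degree
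$m$ which form a basis of $H^0(X_0,mkL_0)$ with the largest possible total weight
$\hat w_m$. By Nakayama's lemma, the corresponding $e^\beta$ form an $R$-basis of
$H^0(\cX,mk\cL)$. By \eqref{NRM}, $\|e^\beta\|_{mk\phi} \leq e^{-\lambda(\beta)}$.
The norm of a wedge product is at most the product of the norms, so
$w_{mk}(\phi) \geq \hat w_m$. Hence
\[
E(\phi) \geq \lim_{m \to \infty} \frac{\hat w_m}{mkN_{mk}}.
\]
The limit is the normalized leading coefficient of the total weight of the
degeneration of $X_0 \subset \bP^{N_k-1}$ with weights $\lambda_i$. It equals the
slope at infinity of the Monge-Amp\`ere energy of $(X_0,\omega)$ along the Bergman
ray
\[
x \longmapsto \frac1k \log \sum_i e^{x\lambda_i}|\bar e_i|^2, \qquad x \geq 0.
\]
The energy is convex along this ray (see \cite{Don05} for both facts). Comparing
with the derivative at $x=0$, we find
\begin{equation} \label{CHO}
E(\phi) \geq \sum_i \frac{\lambda_i}{k}\,m_i, \qquad
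m_i:=\int_{X_0} \frac{|\bar e_i|^2}{\beta_k}\,\frac{\omega_k^n}{V}.
\end{equation}
Here $\beta_k:=\sum_i |\bar e_i|^2$ is the Bergman function, and
$\omega_k \in c_1(L_0)$ is the induced Fubini-Study metric. Note that
$\sum_i m_i=1$.

The Bergman kernel expansion \cite{Zel98,Lu00} gives, in the smooth topology,
\[
\beta_k=N_k\Big(1+\frac{G}{2k}+O(k^{-2})\Big), \qquad \omega_k=\omega+O(k^{-2}).
\]
Consequently, uniformly in $i$,
\[
m_i=\frac{1}{N_k}\Big(1-\frac{G_i}{2k}+O(k^{-2})\Big), \qquad
G_i:=\int_{X_0} G\,|\bar e_i|^2\,\frac{\omega^n}{V}.
\]
The numbers $a_i:=\lambda_i/k-c$ are uniformly bounded. By \eqref{EXP} and
\eqref{CHO},
\[
M(\phi)+O(k^{-1})=2k\Big(E(\phi)-\frac{w_k(\phi)}{kN_k}\Big)
\geq 2k\sum_i a_i\Big(m_i-\frac{1}{N_k}\Big)
=-\frac{1}{N_k}\sum_i a_iG_i+O(k^{-1}).
\]
We have $|G_i| \leq \|G\|_{L^\infty}$, and Jensen's inequality gives
\[
\frac{1}{N_k}\sum_i |G_i|^q \leq \int_{X_0} |G|^q\,\frac{\beta_k}{N_k}\,
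\frac{\omega^n}{V} \longrightarrow \|G\|_{L^q}^q.
\]
Now write $|a_i|=\min\{|a_i|,\rho\}+(|a_i|-\rho)_+$. We estimate the first part of
$\sum_i|a_i||G_i|$ by H\"older's inequality and the second by the uniform bound on
$G_i$. Letting $k \to \infty$ gives \eqref{TRI}.
\end{proof}

\begin{prop} \label{LOW}
For every $\phi \in \cE^p$ we have
$M(\phi) \geq -\|S(\omega)-\bar S\|_{L^q}\,\|\phi\|_p$.
\end{prop}
\begin{proof}
Both sides are invariant under adding constants, so we may assume $\phi(v_0)=0$.
The two integrands in \eqref{TRI} are Lipschitz functions of $\lambda$. By
\eqref{REG}, the inequality \eqref{TRI} therefore holds for $\phi$. Take
$c=E(\phi)$. The first term on the right is at most $\|G\|_{L^q}\|\phi\|_p$. The
second tends to zero as $\rho \to \infty$, since $\sigma_\phi$ has finite first
moment.
\end{proof}

\subsection{Lifting test configurations}
For an ample test configuration $(\cW,\cM)$ of $(X_0,L_0)$, we normalize the
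Donaldson-Futaki invariant $\DF(\cW,\cM)$ as in \eqref{CMD}, with the weights of
the central fiber in place of the $\lambda_i'$. Its norm $\|(\cW,\cM)\|_2$ is the
standard deviation of its Duistermaat-Heckman measure. These are the conventions
of \cite{BHJ17}. We use the following result.

\begin{thm}[Hisamoto, Theorem 1.1 in \cite{His26}] \label{HIS}
For a polarized manifold $(X_0,L_0)$,
\[
\inf_{\omega \in c_1(L_0)} \|S(\omega)-\bar S\|_{L^2}
=\supp_{(\cW,\cM)} \frac{-\DF(\cW,\cM)}{\|(\cW,\cM)\|_2},
\]
where $(\cW,\cM)$ runs through the normal ample test configurations with reduced
central fiber.
\end{thm}

In \cite{His26} the numerator is the non-Archimedean K-energy of an arbitrary test
configuration. The two forms are equivalent. Indeed, a normalized base change makes
the central fiber reduced and scales the K-energy and the norm by the same factor,
and the K-energy then equals $\DF$ \cite[Section 7]{BHJ17}.

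\begin{lem} \label{LIF}
Let $(\cW,\cM)$ be a normal ample test configuration of $(X_0,L_0)$ with reduced
central fiber. For every large integer $d$, there is a model $(\cX',\cL')$ of
$(X,L)$ over $R_d$ with special fiber $\cW_0$, whose metric is the pullback of some
$\phi \in \cH$, and which satisfies
\[
M(\phi)=\CM(\cX',\cL')=\frac1d\DF(\cW,\cM), \qquad
\|\phi\|_2=d_2(\cX',\cL')=\frac1d\|(\cW,\cM)\|_2.
\]
\end{lem}
\begin{proof}
Take $k$ large and divisible, and put $N:=N_k$. There are a basis $(\bar e_i)$ of
$H^0(X_0,kL_0)$ and integers $\lambda_i$ such that $(\cW,k\cM)$ is the closure in
$\bP^{N-1} \times \C$ of the family $\gamma(s) \cdot X_0$, where
$\gamma(s):=\mathrm{diag}(s^{-\lambda_i})$. Lift $(\bar e_i)$ to an $R$-basis
$(e_i)$ of $H^0(\cX,k\cL)$. This embeds $\cX$ in $\bP^{N-1}_R$.

Embed the Hilbert scheme of $\bP^{N-1}$ equivariantly in the projectivization of a
representation $U$ of $\mathrm{GL}_N$. The family $\cX$ is represented by a vector
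$x_0+tx_1$, with $0 \neq x_0 \in U$ and $x_1 \in U \otimes R$. Let $d$ exceed the
difference of the largest and the smallest weight of $\gamma$ on $U$, and put
$t=s^d$. Then $s^d\gamma(s)x_1$ has strictly larger order in $s$ than
$\gamma(s)x_0$. So the points $[\gamma(s)(x_0+s^dx_1)]$ and $[\gamma(s)x_0]$ have
the same specialization at $s=0$. In other words, the flat closure $\cX'$ of
$\gamma(s) \cdot X$ in $\bP^{N-1}_{R_d}$ has special fiber $\cW_0$.

The scheme $\cX'$ is normal, because its generic fiber is smooth and its special
fiber is reduced. Put $\cL':=\frac1k\cO(1)$. The metric of $(\cX',\cL')$ is the
pullback of
\[
\phi:=\frac1k \max_i \Big(\log|e_i|+\frac{\lambda_i}{d}\Big) \in \cH.
\]

For large $m$, choose exponents $\beta$ of degree $m$ whose monomials form a basis
of $H^0(\cW_0,\cO(m))$. Their weights are $\lambda(\beta)=\sum_i\beta_i\lambda_i$.
By Nakayama's lemma, the sections $s^{-\lambda(\beta)}e^\beta$ form a basis of
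$H^0(\cX',mk\cL')$. The same monomials form a basis on the general fiber of $\cW$,
so the $\bar e^\beta$ form a basis of $H^0(X_0,mkL_0)$. By Nakayama's lemma again,
the $e^\beta$ form a basis of $H^0(\cX,mk\cL)$. Thus the numbers $\lambda_i'$ in
\eqref{CMD}, in degree $mk$, are exactly the weights $\lambda(\beta)$ divided by
$d$. This gives the formulas for $\CM$ and $d_2$. Those for $M(\phi)$ and
$\|\phi\|_2$ follow from the equality case of \eqref{CMM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $\kappa:=\inf_\omega\|S(\omega)-\bar S\|_{L^2}$. Proposition \ref{LOW} with
$p=q=2$, Lemma \ref{LIF} and Theorem \ref{HIS} give
\[
\kappa \geq \supp_{\phi \in \cE^2} \frac{-M(\phi)}{\|\phi\|_2}
\geq \supp_{\phi \in \cH} \frac{-M(\phi)}{\|\phi\|_2}
\geq \supp_{(\cW,\cM)} \frac{-\DF(\cW,\cM)}{\|(\cW,\cM)\|_2}=\kappa.
\]
This proves the first two equalities. Lemma \ref{LIF} and Theorem \ref{HIS} also
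show that the supremum over models is at least $\kappa$. The base change of $\cX$
to $R_d$ is smooth and has the same special fiber. Applying Proposition \ref{LOW}
to it and using \eqref{CMM}, we see that this supremum is at most $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MIN}]
By Theorem \ref{HIS}, condition (1) is equivalent to $\kappa=0$. If $\kappa=0$,
then Proposition \ref{LOW} gives $M \geq 0$ on $\cH$, over $\bK$ and over each
finite extension of $\bK$. Then (2) follows from \eqref{CMM}, and (3) follows from
\eqref{REG} and $M(0)=0$.

If (1) fails, there is a normal ample test configuration with reduced central fiber
and negative Donaldson-Futaki invariant. Lemma \ref{LIF} turns it into a model with
$\CM(\cX',\cL')<0$ and a metric $\phi \in \cH$ with $M(\phi)<0$. So (2) and (3)
both fail.
\end{proof}

\begin{rem}
If the supremum in Theorem \ref{HIS} is positive and attained by a test
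configuration, then Lemma \ref{LIF} shows that all three suprema in Theorem
\ref{MAIN} are attained. We do not know whether the supremum over $\cE^2$ is
attained whenever it is positive.
\end{rem}

\end{document}
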